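# Internal Diffusion Limited Aggregation on Percolation Clusters: Polylogarithmic Fluctuation Estimates via Second-Order Correctors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study internal diffusion limited aggregation on the infinite cluster of supercritical bond percolation in $\mathbb Z^d$, $d\ge2$. The aggregate of $n$ particles is known to be a Euclidean ball to leading order. We prove that it deviates from this ball by at most a power of $\log n$. We also prove that the deviation eventually exceeds $(\log n)^\gamma$ for every $\gamma<1+\frac1{2(d-1)}$, so that the logarithmic bounds valid on the full lattice are false on the cluster. The upper bound comes from a second-order homogenization corrector with polylogarithmic Lipschitz constant, which gives harmonic functions on the cluster a mean-value property with an error of surface order. The results hold throughout the supercritical phase and extend to independent conductances.

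## 1. Introduction

Internal diffusion limited aggregation (IDLA) grows a subset of a graph by the rule
$$A_0=\emptyset,\qquad A_n=A_{n-1}\cup\{\text{the first site outside }A_{n-1}\text{ visited by }X^n\},$$
where $X^1,X^2,\dots$ are independent random walks started at the origin. We take as the graph the infinite cluster $\mathcal C$ of supercritical bond percolation in $\mathbb Z^d$. Let $\theta$ be its density, let $B_r$ be the open Euclidean ball, with volume $|B_r|$, and define $r_n$ by $\theta|B_{r_n}|=n$. The fluctuation of the aggregate is
$$\delta_n:=\inf\{\delta\ge0:\ \mathcal C\cap B_{r_n-\delta}\subset A_n\subset B_{r_n+\delta}\}.\tag{1}$$
The inner bound of Shellef [21] and the outer bound of Duminil-Copin, Lucas, Yadin and Yehudayoff [13] give the shape theorem $\delta_n=o(r_n)$. To our knowledge, no rate was known in any dimension.

We determine $\delta_n$ up to the power of the logarithm. Almost surely, for all large $n$,
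$$(\log n)^{\gamma}\le\delta_n\le(\log n)^{C}\qquad\text{for any fixed }\gamma<1+\frac1{2(d-1)}.\tag{2}$$
We do not identify the exact power, and our constant $C$ is not explicit.

On the full lattice the theory is much older. The model was introduced by Meakin and Deutch [20]. Lawler, Bramson and Griffeath [19] proved the shape theorem, and Lawler [18] obtained a polynomial rate. Asselah and Gaudillière [6, 7] and Jerison, Levine and Sheffield [16, 17] then reached logarithmic rates. The best bounds are $O(\log n)$ for $d=2$ and $O(\sqrt{\log n})$ for $d\ge3$. By (2), neither survives the removal of an arbitrarily small fraction of the edges.

The lattice proofs need precise potential theory, in particular an accurate mean-value property for discrete harmonic functions. On the cluster this is a question of homogenization. Barlow [8] proved Gaussian heat kernel bounds. Armstrong and Dario [4] established quantitative homogenization and constructed harmonic functions of polynomial growth. Dario [10] obtained optimal bounds for the first-order corrector, Gu [15] estimated its flux, and Dario and Gu [11] proved gradient bounds and a nearly optimal local limit theorem for the heat kernel. The related obstacle problem with uniformly elliptic coefficients is studied in [2].

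Even an optimal estimate on the size of the homogenization error does not give (2) directly. The relevant potential has size $r_n^2$ and vanishes quadratically at the boundary of the aggregate. A relative error $1/r_n$ therefore locates the boundary only to within $r_n^{1/2}$.

We get past this with an idea of Bella, Fehrman, Fischer and Otto [9]. For uniformly elliptic equations in $d\ge3$, they show that the second-order corrector has a well-controlled gradient even when the corrector itself grows, and they use it to gain accuracy in weak norms. We construct such a corrector on the cluster, in every dimension $d\ge2$. It makes the residual of the two-scale expansion small at every site. Testing the expansion against Green's functions then yields the mean-value property.

## 2. Basic Concepts in Homogenization on Percolation Clusters

Each nearest-neighbor edge $xy$ carries a conductance $a(xy)\in[0,1]$ and is called *open* if $a(xy)>0$. The assumptions on the law of $a$ are in Definition 1. The operator
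$$Lu(x):=\sum_{y\sim x}a(xy)\big(u(y)-u(x)\big)$$
generates a continuous-time walk $X$ with law $\mathbf P_x$, symmetric kernel $p_t(x,y)$ and semigroup $P_t$. For Bernoulli conductances its jump chain is simple random walk on the cluster. We call $u$ *harmonic* where $Lu=0$.

For a finite set $D\subset\mathcal C$ with exit time $\tau$, let $G_D(x,y)$ be the expected time spent at $y$ before $\tau$. This function is symmetric, vanishes outside $D$, and satisfies $-LG_D(\cdot,y)=1_{\{y\}}$ in $D$. For $x\in D$ and $y\notin D$,
$$\mathbf E_xu(X_\tau)-u(x)=\sum_{z}G_D(x,z)Lu(z),\qquad \mathbf P_x[X_\tau=y]=\sum_{z\sim y}G_D(x,z)a(zy).\tag{3}$$

The *first-order corrector* is the sublinear map $\phi:\mathcal C\to\mathbb R^d$, unique up to an additive constant, such that $Y(x):=x+\phi(x)$ is harmonic; see [4, 10]. Products of these harmonic coordinates satisfy $L(Y_iY_j)=\Gamma_{ij}$, where
$$\Gamma_{ij}(x):=\sum_{y\sim x}a(xy)\big(Y_i(y)-Y_i(x)\big)\big(Y_j(y)-Y_j(x)\big).\tag{4}$$
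We set $\Gamma=0$ off $\mathcal C$. Uniqueness of $\phi$ makes $\Gamma$ stationary, and the lattice symmetries give $\mathbb E\Gamma=2\theta\bar a\,\mathrm{Id}$. The constant $\bar a$ is finite by (F2) below, and positive because $Y$ is not constant. The homogenized operator is $\bar a\Delta$.

A *second-order corrector* is a symmetric matrix field $\psi$ that removes the oscillation of $\Gamma$:
$$\Gamma+L\psi=2\bar a\,\mathrm{Id}.\tag{5}$$
An approximate solution on a large ball will suffice. The *two-scale expansion* of a smooth function $\bar u$, anchored at $x_0\in\mathcal C$, is
$$u(x):=\bar u(Y(x))+\frac12\sum_{i,j}\big(\psi_{ij}(x)-\psi_{ij}(x_0)\big)\,\partial_i\partial_j\bar u(Y(x)).\tag{6}$$
Only differences of $\psi$ enter, so we need to control its Lipschitz constant and not its size.

We use the following known results. Throughout, $C$ denotes a constant that depends only on $d$ and the law of the conductances.

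**(F1)** ([14, Theorems 8.18 and 8.21], [3, Theorem 1.1].) The probability that the cluster of $0$ is finite and has diameter at least $k$ is at most $Ce^{-k/C}$. The graph distance on $\mathcal C$ satisfies
$$\mathbb P\big[x,y\in\mathcal C,\ \operatorname{dist}_{\mathcal C}(x,y)>C|x-y|\big]\le Ce^{-|x-y|/C}.$$

**(F2)** ([10, Theorem 1].) For all $x,y\in\mathbb Z^d$ and $v\ge1$,
$$\mathbb P\big[x,y\in\mathcal C,\ |\phi(x)-\phi(y)|\ge v\log^{1/2}(2+|x-y|)\big]\le C\exp(-v^{1/C}/C).$$

**(F3)** ([11, Theorems 1 and 3].) There are random variables $\mathcal M(x)$ with $\mathbb P[\mathcal M(x)\ge v]\le C\exp(-v^{1/C}/C)$ such that, for $x,y\in\mathcal C$, every open edge $xx'$ and $t\ge\max\{\mathcal M(x),|x-y|\}$,
$$p_t(x,y)+t^{1/2}|p_t(x,y)-p_t(x',y)|\le\mathcal M(x)\,t^{-d/2}e^{-|x-y|^2/(Ct)}.$$
In [11] the gradient is averaged over a ball around $x$. We take the smallest admissible radius and absorb the volume of that ball into $\mathcal M(x)$.

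**(F4)** (Davies' bound [12].) For $0\le\mu\le1$ and every environment, $p_t(x,y)\le\exp(-\mu|x-y|+C\mu^2t)$.

**(F5)** Let $Z$ depend on finitely many conductances, and let $Z^{(e)}$ be obtained by resampling $a(e)$. For $q\ge2$,
$$\|Z-\mathbb EZ\|_q\le Cq\Big(\sum_e\|Z-Z^{(e)}\|_q^2\Big)^{1/2}.$$
This is Burkholder's inequality for the martingale that reveals the edges one at a time.

## 3. Main Results

**Definition 1.** Let $d\ge2$. We call the ensemble *supercritical* if the conductances are independent and identically distributed, take values in $\{0\}\cup[\lambda,1]$ for some $\lambda>0$, and $\mathfrak p:=\mathbb P[a(e)>0]$ exceeds the bond percolation threshold of $\mathbb Z^d$. We write $\mathcal C$ for the infinite open cluster and $\theta:=\mathbb P[0\in\mathcal C]$. If $0\in\mathcal C$, then $\mathbf P$ denotes the law, in the given environment, of the IDLA process driven by independent copies of $X$.

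All ensembles below are supercritical. The value $\mathfrak p=1$ is allowed and corresponds to uniformly elliptic conductances.

**Theorem 2.** *There is a constant $C$ such that, for every $k$,*
$$\mathbb E\Big[1_{\{0\in\mathcal C\}}\,\mathbf P\big[\delta_n>(\log n)^C\big]\Big]=O(n^{-k}).$$
*In particular, almost surely on $\{0\in\mathcal C\}$, we have $\delta_n\le(\log n)^C$ for all large $n$.*

As soon as edges can be closed, the power must be larger than one.

**Theorem 3.** *Let $\mathfrak p<1$ and $\gamma<1+\frac1{2(d-1)}$. Almost surely on $\{0\in\mathcal C\}$, we have $\delta_n\ge(\log n)^\gamma$ for all large $n$.*

The threshold comes from traps: chambers of volume about $(\log n)^{d/(d-1)}$, attached to the cluster by a pipe of length about $\log n$. The square root of the product of these two numbers is $(\log n)^{1+1/(2(d-1))}$.

For the remaining statements we fix some conventions. The parameter $R$ is large. The letter $K$ denotes a number of the form $(\log R)^C$ and may change from line to line, while $K_0,K_1,K_2$ are fixed numbers of this form. A quantity is *negligible* if it is $O(R^{-k})$ for every $k$, uniformly in the other variables. We write $\langle\cdot\rangle=1+|\cdot|$.

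**Theorem 4.** *There is an event $\Omega_R$, whose complement has negligible probability, on which a symmetric matrix field $\psi$ on $\mathcal C$ exists with*
$$|\psi(x)-\psi(y)|\le K|x-y|,\qquad|\Gamma(x)+L\psi(x)-2\bar a\,\mathrm{Id}|\le K/R\tag{7}$$
*for all $x,y\in\mathcal C\cap B_{2R}$.*

## 4. Strategy of the Proof

We first collect what (F1)–(F4) give on a ball of polynomial size.

**Lemma 5.** *Outside an event of negligible probability, and for a suitable additive constant in $\phi$, the following statements hold.*

*(a) For $x,y\in\mathcal C\cap B_{R^4}$ we have $|\phi(x)|\le K_0$ and $\operatorname{dist}_{\mathcal C}(x,y)\le K|x-y|$. Finite clusters meeting $B_{R^4}$ have diameter at most $K$.*

*(b) For $x\in\mathcal C\cap B_{R^4}$, every open edge $xx'$, $y\in\mathcal C$ and $t\ge0$,*
$$p_t(x,y)+\langle t\rangle^{1/2}|p_t(x,y)-p_t(x',y)|\le K\langle t\rangle^{-d/2}\exp\Big(-\frac{|x-y|}{K\langle t\rangle^{1/2}}\Big).\tag{8}$$

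*(c) For $x\in\mathcal C\cap B_{R^3}$ and $t\le R^3$, the $\mathbf P_x$-probability of moving farther than $K\langle t\rangle^{1/2}$ from $x$ by time $t$ is negligible.*

Summing (8) along a shortest open path gives, for $x,x'\in\mathcal C\cap B_{R^3}$,
$$|p_t(x,y)-p_t(x',y)|\le\frac{K|x-x'|}{\langle t\rangle^{(d+1)/2}},\qquad|P_tf(x)-P_tf(x')|\le\frac{K|x-x'|}{\langle t\rangle^{1/2}}\sup|f|.\tag{9}$$

As in [9], the corrector estimate starts from a sensitivity bound for spatial averages. Here we average the source term of (5). We bound the influence of one edge through the variational principle, as Wehr [22] did for effective resistances.

**Proposition 6.** *Let $F$ be $1_{\mathcal C}-\theta$ or one of the functions $(\Gamma_{ij}-2\bar a\delta_{ij})1_{\mathcal C}$. Outside an event of negligible probability, every lattice cube $Q\subset B_{R^4}$ of side $\ell$ satisfies $|\sum_QF|\le K\ell^{d-1}$.*

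Let $\Omega_R$ be the event on which Lemma 5 and Proposition 6 hold. The next four statements are deterministic and hold on $\Omega_R$. The first converts averages into a weak norm by summation over dyadic scales, as in [5, 9]. Together with (9) it yields Theorem 4.

**Lemma 7.** *Let $F$ and $Q$ be as in Proposition 6, with $\ell$ a power of two. If $f:Q\to\mathbb R$ satisfies $|f|\le M\ell$ and $|f(x)-f(y)|\le M|x-y|$, then $|\sum_QfF|\le KM\ell^d$.*

Theorem 4 makes the residual of the two-scale expansion small pointwise.

**Lemma 8.** *Let $1\le\ell\le R$ and $x_0\in\mathcal C\cap B_R$. Let $\bar u\in C^4(\mathbb R^d)$ satisfy $|\nabla^k\bar u|\le\ell^{-k}$ for $1\le k\le4$. Then the expansion (6) satisfies*
$$|u-\bar u|\le K\ell^{-1},\qquad|Lu-\bar a\Delta\bar u|\le K\ell^{-3}\qquad\text{on }\mathcal C\cap B_{R+1}\cap B_{20\ell}(x_0).$$

Write $D_s:=\mathcal C\cap B_s$, with exit time $\tau_s$ and Green's function $G_s$. Let $\partial D_s$ be the set of sites outside $D_s$ joined to it by an open edge, and put $\rho_s(x):=1+s-|x|$.

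**Proposition 9.** *For $1\le s\le R$ and $x,z\in D_s$,*
$$G_s(x,z)\le K\rho_s(x)\rho_s(z)\langle x-z\rangle^{-d}.\tag{10}$$
*Moreover,*
$$\mathbf E_z\tau_s\le Ks\rho_s(z),\qquad\mathbf E_z|X_{\tau_s}-z|\le K\rho_s(z),\qquad\sum_xG_s(x,z)^2\le K\rho_s(z)^4.\tag{11}$$

The central estimate is the following counterpart of the lattice mean-value properties in [6, 16].

**Proposition 10.** *Let $0\in\mathcal C$ and $4\le s\le R$. For $z\in D_s$ with $|z|\ge3s/4$,*
$$\Big|\sum_xG_s(x,z)-\theta|B_s|G_s(0,z)\Big|\le K\rho_s(z)^2.\tag{12}$$
*If $h\ge0$ on $D_s\cup\partial D_s$ is harmonic in $D_s$, then*
$$\Big|\sum_{D_s}h-\theta|B_s|h(0)\Big|\le K\sum_{\partial D_s}h.\tag{13}$$

One inequality connects potential theory to the aggregate, in both theorems. It is a supermartingale form of the Laplace transform bound of Asselah and Gaudillière [6, 7], and is close to the harmonic martingales of [16, 17].

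**Lemma 11.** *Let $0\in\mathcal C$, and let $w:\mathcal C\to(0,\infty)$ satisfy $Lw\le0$ outside a set $Z$. Then*
$$\mathbf E\Big[1_{\{A_n\cap Z=\emptyset\}}\prod_{x\in A_n}w(x)\Big]\le w(0)^n.$$

As in [7, 13, 16], we deduce the outer bound from the inner one by showing that a walk cannot cross a sparsely occupied shell.

## 5. Error representation of the two-scale expansion

*Proof of Lemma 8.* Across an edge, $Y$ and $\psi$ change by at most $K$. Since $LY=0$, Taylor's formula gives
$$L[\bar u(Y)]=\frac12\sum_{i,j}\Gamma_{ij}\,\partial_i\partial_j\bar u(Y)+O(K\ell^{-3}).$$
For the same reason, $v:=\partial_i\partial_j\bar u(Y)$ satisfies $|Lv|\le K\ell^{-4}$ and changes by at most $K\ell^{-3}$ across an edge. By (7), $\tilde\psi:=\psi_{ij}-\psi_{ij}(x_0)$ satisfies $|\tilde\psi|\le K\ell$. Therefore
$$L(\tilde\psi v)(x)=vL\tilde\psi+\tilde\psi Lv+\sum_{y\sim x}a(xy)\big(\tilde\psi(y)-\tilde\psi(x)\big)\big(v(y)-v(x)\big)=vL\psi_{ij}+O(K\ell^{-3}).$$
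Adding these identities, we get
$$Lu=\frac12\sum_{i,j}(\Gamma_{ij}+L\psi_{ij})\,\partial_i\partial_j\bar u(Y)+O(K\ell^{-3}).$$
Now use (7), $\ell\le R$, and $|\Delta\bar u(Y(x))-\Delta\bar u(x)|\le K\ell^{-3}$. The bound on $u-\bar u$ follows from $|\phi|\le K_0$ and $|\tilde\psi|\le K\ell$. ∎

## 6. Proof of Theorem 2: Translating the mean-value property into fluctuation estimates

*Proof of Lemma 11.* Condition on $A_{n-1}$, and suppose that it does not meet $Z$. Then $w(X^n)$ is a bounded supermartingale until $X^n$ leaves $A_{n-1}$. So the value of $w$ at the added site has conditional expectation at most $w(0)$. The claim follows by induction. ∎

*Proof of Theorem 2.* Fix an environment in $\Omega_R$ with $0\in\mathcal C$. We show that, up to negligible $\mathbf P$-probability, $\delta_n\le K$ for all $n$ with $r_n\le R/2$. The theorem then follows by taking $R=2r_n$ and applying the Borel–Cantelli lemma.

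*Step 1. The probability of missing a site.* Let $z\in D_s$ with $\rho_s(z)\le K$, and put $g:=G_s(\cdot,z)$. By (11), there is $\mu=1/K$ with $\mu^2\sum g^2\le\frac14$. Thus $w:=1-\mu g$ takes values in $[\frac12,1]$.

We have $Lw=0$ in $D_s\setminus\{z\}$. Outside $D_s$ we have $Lw\le0$, because $w$ attains its maximum there. Moreover, $\log(1-v)\ge-v-v^2$ for $0\le v\le\frac12$, so
$$\prod_{A_n}w\ge\exp\Big(-\mu\sum g-\tfrac14\Big).$$
Lemma 11 with $Z=\{z\}$ gives
$$\mathbf P[z\notin A_n]\le2\exp\Big(-\mu\Big(ng(0)-\sum g\Big)\Big).\tag{14}$$

*Step 2. The inner bound.* Let $z\in D_{R/2}$ and $s=|z|+K_1$. By (7), the function $q:=|Y|^2+\operatorname{tr}\psi$ satisfies $Lq\le4d\bar a$ in $D_s$, and
$$q(X_{\tau_s})-q(z)\ge s^2-|z|^2-Ks\ge(K_1-K)s,$$
where $K$ does not depend on $K_1$. By (3), we can fix $K_1$ such that $\sum_xG_s(x,z)=\mathbf E_z\tau_s\ge s$. By (12), we can then fix $K_2\ge3K_1$ such that
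$$\theta|B_s|\,G_s(0,z)\ge s/2\qquad\text{if }|z|\ge K_2.\tag{15}$$

Suppose that $|z|\ge K_2$ and $r_n\ge s+H$ for some $H>0$. Then $n\ge\theta|B_s|(1+dH/s)$, so (12) and (15) give
$$ng(0)-\sum g\ge H-K.$$

If $|z|<K_2$, take instead $s=K_1+K_2+1$. The function $G_s(0,\cdot)$ is superharmonic in $D_s$. Using the minimum principle, monotonicity in the domain, and (15), we find
$$G_s(0,z)\ge\min_{y\in\partial D_{K_2}}G_{|y|+K_1}(0,y)\ge1/K.$$
By (11), we then have $ng(0)-\sum g\ge n/K-K$.

Insert both cases into (14) and take a union bound. We obtain a power $H_1$ of $\log R$ such that, up to negligible probability,
$$\mathcal C\cap B_{r_n-H_1}\subset A_n\qquad\text{whenever }r_n\le R/2.\tag{16}$$

*Step 3. The outer shell is sparsely occupied.* Let $H\ge H_1$ be a power of $\log R$, to be chosen. From now on, $K$ may depend on $H_1$ but not on $H$. Fix $n$ with $r:=r_n\le R/2$, and put
$$s:=r-H_1,\qquad S:=r+H,\qquad\mathcal G_n:=\{D_s\subset A_n\subset B_S\}.$$
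For $z\in\mathcal C$ with $r+H/2\le|z|<r+H/2+1$, let $N_z:=|A_n\cap B_{H/8}(z)|$. We claim that, if $H$ is a sufficiently high power of $\log R$,
$$\mathbf P\big[\mathcal G_n,\ N_z\ge H^{d-1/2}\big]\text{ is negligible}.\tag{17}$$
If $s<4$, then $N_z\le n\le K$ and there is nothing to prove. Otherwise consider
$$h:=H^{-2}\sum_{y\in\mathcal C\cap B_{H/4}(z)}G_S(\cdot,y).$$
This function is superharmonic in $D_S$ and harmonic in $D_s$.

For $x\in\mathcal C\cap B_{H/8}(z)$, the value $H^2h(x)$ is at least the expected exit time from $B_{H/8}(x)$. By Lemma 5(c), it follows that $h(x)\ge1/K$.

In the other direction, (10) and $\rho_S(x)\le H+|x-z|$ give, on $D_S$,
$$h(x)\le\frac{K\rho_S(x)H^{d-1}}{(H+|x-z|)^d}\le K\Big(\frac H{H+|x-z|}\Big)^{d-1}.$$
On $\partial D_s$ we have $\rho_S\le3H$, and a ball of radius $v\ge1$ contains at most $Cv^{d-1}$ sites of $\partial D_s$. Therefore
$$\sum_{\partial D_s}h\le KH^{d-1},\qquad h(0)\le K(H/r)^{d-1},\qquad\sum h^2\le KH^d.$$
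Since $n-\theta|B_s|\le CH_1r^{d-1}$, the mean-value property (13) yields
$$nh(0)-\sum_{D_s}h\le KH^{d-1}.$$

Apply Lemma 11 with $w=1+h/H$ and $Z=\mathcal C\setminus B_S$. On $\mathcal G_n$,
$$\sum_{A_n}\log w\ge\frac1H\sum_{D_s}h-\frac1{H^2}\sum h^2+\frac{N_z}{KH}.$$
Hence the probability in (17) is at most $\exp(KH^{d-2}-H^{d-3/2}/K)$. This proves the claim.

*Step 4. The outer bound.* Condition on $A_n$, and suppose that $\mathcal G_n$ holds and that $N_z<H^{d-1/2}$ for all $z$ as in Step 3. To settle outside $B_S$, the next walk must visit such a site $z$, and then remain in $W:=A_n\cap B_{H/8}(z)$ until it leaves $B_{H/8}(z)$.

By (8), there is a time $t_0=KH^{2-1/d}$ such that $\mathbf P_x[X_{t_0}\in W]\le\frac12$ for all $x\in W$. The probability of remaining in $W$ up to time $t_1:=t_0\lceil\log^2R\rceil$ is therefore negligible. On the other hand, $t_1^{1/2}\le KH^{1-1/(2d)}$. If $H$ is a sufficiently high power of $\log R$, Lemma 5(c) shows that leaving $B_{H/8}(z)$ by time $t_1$ has negligible probability as well.

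Together with (17), this shows that $\mathbf P[\mathcal G_n,\ A_{n+1}\not\subset B_{r_n+H}]$ is negligible. Now $A_1=\{0\}$. If (16) holds and $n+1$ is the first index with $A_{n+1}\not\subset B_{r_{n+1}+H}$, then the event just estimated occurs. A union bound over $n\le CR^d$ completes the proof. ∎

## 7. Proof of Theorem 3: Slow filling of traps

We may assume that $\gamma>1$. For large $n$ and a small constant $\varepsilon>0$, put
$$r:=r_n,\qquad H:=(\log n)^\gamma,\qquad\ell:=\lfloor\varepsilon\log n\rfloor,\qquad m:=\lfloor\ell^{1/(d-1)}\rfloor.$$
In this section we use the previous results with $R=10H$, so that $K$ is a power of $\log\log n$.

Let $y\in\mathbb Z^d$ satisfy $\big||y|-(r-2H)\big|\le\sqrt d$, and put $\nu:=y/|y|$. Define the sets of lattice sites
$$\Lambda:=y+[-2\ell,2\ell]^d,\qquad\Pi:=y+[-m,0]^d,\qquad D:=B_{8H}(y),\qquad\mathcal A:=D\setminus B_H(y).$$
Let $\Sigma_k:=\{x:kH\le|x-y|<kH+1\}$. Let $O$ be the set of sites $x\notin D$ that are adjacent to $D$ and satisfy $(x-y)\cdot\nu\ge4H$. Note that $\Lambda\subset B_{H/2}(y)$. An *edge of $\Lambda$* is an edge with both endpoints in $\Lambda$.

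*Step 1. Typical surroundings.* Call $x\in\Sigma_2\cup\Sigma_3$ *deep* if an open path joins it to the complement of $B_{H/2}(x)$. We claim that, for some $c_0=c_0(d)>0$, the following conditions hold together with probability at least $\frac12$.

- **(T1)** From every deep site, the walk leaves $\mathcal A$ through $O$ with probability at least $c_0$.
- **(T2)** For deep sites $x\in\Sigma_2$ and $x'\in\Sigma_3$, we have $G_{\mathcal A}(x,x')\le KH^{2-d}$.
- **(T3)** An open path that uses no edge of $\Lambda$ joins the surface of $\Lambda$ to the complement of $D$.

These conditions depend only on the edges that meet $D$ and are not edges of $\Lambda$.

Condition (T3) holds if $\mathcal C$ meets $\Lambda$, and the probability of this tends to one. For the other two, work on $\Omega_R$ translated to $y$. There all deep sites belong to $\mathcal C$, and (T2) follows from (10) with $s=8H$.

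For (T1), let $\bar b$ be harmonic in the annulus $\{1<|x|<8\}\subset\mathbb R^d$. Take its boundary data smooth, not identically zero, with values in $[0,1]$, and supported in $\{|x|=8,\ x\cdot\nu\ge5\}$. Extend $\bar b$ to a function in $C_c^4(\mathbb R^d)$. By the strong maximum principle, $\bar b\ge2c_0$ on $\{2\le|x|\le4\}$, and by rotation $c_0$ does not depend on $\nu$.

Apply Lemma 8 to $\bar u=\bar b((\cdot-y)/H)$ at scale $H$, anchored at the starting point $x$. The exit time $\tau$ from $\mathcal A$ has mean at most $KH^2$ by (11). So (3) gives
$$2c_0\le\bar u(x)\le\mathbf E_x\bar u(X_\tau)+K/H\le\mathbf P_x[X_\tau\in O]+K/H.$$
This proves (T1).

*Step 2. Existence of a trap.* Condition on all edges other than those of $\Lambda$, and suppose that (T1)–(T3) hold. Select a surface site $v$ of $\Lambda$ from which a path as in (T3) starts. Let the *pipe* be the straight path from $y$ to $y+2\ell e_1$. We impose the following conditions on the edges of $\Lambda$.

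- The edges of the pipe and the edges within the surface of $\Pi$ are open.
- A fixed path of length at most $C\ell$ from $y+2\ell e_1$ to $v$, within the surface of $\Lambda$, is open.
- All other edges that leave $\Pi$ or meet an interior site of the pipe are closed.
- The set $W$ of sites of $\Pi$ that lie on its surface, or are joined to it by an open path in $\Pi$, has at least $\theta|\Pi|/2$ elements.

The first three conditions prescribe at most $C(m^{d-1}+\ell)\le C\ell$ edges. This is the surface-order cost of isolating a large cluster, as in [1]. The fourth condition depends on different edges. It has probability at least $\theta/2$, because $\mathbb E|W|\ge\theta|\Pi|$ and $|W|\le|\Pi|$.

Call $y$ *good* if these four conditions and (T1)–(T3) all hold. For small $\varepsilon$, this has probability at least $r^{-1/4}$. There are at least $r^{1/2}$ admissible sites $y$ at mutual distance at least $20H$, and the corresponding events are independent. By the Borel–Cantelli lemma, almost surely a good site exists for all large $n$.

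By (F1) and $\gamma>1$, almost surely for large $n$, no finite cluster of diameter at least $H$ meets $B_{2r}$. Hence $W\subset\mathcal C$. Also, every site of $\mathcal C\cap(\Sigma_2\cup\Sigma_3)$ is deep.

*Step 3. A superharmonic function.* Fix a good $y$. From now on all sets are intersected with $\mathcal C$. Put $g:=G_D(\cdot,y)$. A unit current flows through each of the $2\ell$ edges of the pipe, and their conductances are at most one. Thus $g(y)\ge2\ell$. A walk started in $W$ must visit $y$ before it leaves $D$, so
$$g=g(y)\ge2\ell\quad\text{on }W.$$

Next, fix $x'\in\Sigma_3$ and put $M:=\max_{\Sigma_2}G_D(\cdot,x')$. By the maximum principle, $G_D(\cdot,x')\le M$ in $B_{2H}(y)$. Stopping a walk from $\Sigma_2$ when it leaves $\mathcal A$, and using (T1) and (T2), we get
$$M\le KH^{2-d}+(1-c_0)M.$$
By symmetry, $g(x')=G_D(y,x')\le M\le KH^{2-d}$.

For $x\in D$, let $b(x)$ be the probability that the walk from $x$ leaves $D$ through $O$. Set $b=1_O$ outside $D$. By (T1), $b\ge c_0$ on $\Sigma_3$. Hence there is $\alpha=KH^{2-d}$ such that $g\le\alpha b$ on $\Sigma_3$. By the maximum principle, this inequality holds everywhere outside $B_{3H}(y)$. Define
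$$w:=1+\frac{g-\alpha b}{2\ell}.$$
Since $\alpha\le K\le\ell$, we have $w\ge1-\alpha/(2\ell)\ge e^{-\alpha/\ell}$ everywhere, and $w\ge\frac32$ on $W$.

In $D$ we have $Lw=-\frac1{2\ell}1_{\{y\}}\le0$. At a site outside $D\cup O$ we have $w=1$, while $w\le1$ at its neighbors. Thus $Lw\le0$ outside $O$. In addition, $w(0)=1$.

*Step 4. Conclusion.* We have $W\subset B_{r-H}$ and $O\cap B_{r+H}=\emptyset$. If $\delta_n<H$, then $W\subset A_n$ and $A_n\cap O=\emptyset$, and so
$$\sum_{A_n}\log w\ge|W|\log\tfrac32-\frac{\alpha|D|}\ell\ge\frac{m^d}C-\frac{KH^2}\ell.$$
The assumption on $\gamma$ says that $2\gamma-1<d/(d-1)$, so $KH^2/\ell=o(m^d)$. Lemma 11 gives
$$\mathbf P[\delta_n<H]\le\exp(-m^d/C).$$
Since $m^d/\log n\to\infty$, this is summable in $n$. The Borel–Cantelli lemma finishes the proof. ∎

## 8. Proof of Proposition 9: Estimate on the Green's function near the boundary

We drop the index $s$ from $\tau$, $\rho$ and $G$.

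*Step 1. Survival probability.* We show that
$$\mathbf P_z[\tau>t]\le K\rho(z)\langle t\rangle^{-1/2}.\tag{18}$$
Choose a unit vector $\nu$ with $\nu\cdot z=|z|$. The function $f:=s+1+K_0-\nu\cdot Y$ is harmonic, is nonnegative on $D_s\cup\partial D_s$, and satisfies $f(z)\le K\rho(z)$. Put $\ell:=\langle t\rangle^{1/2}$. We may assume that $t\ge1$ and $f(z)<\ell$, since otherwise (18) is trivial.

Let $T$ be the minimum of $\tau$ and the first time at which $f(X)\ge\ell$. Optional stopping gives
$$\mathbf P_z[T<\tau]\le f(z)/\ell,\qquad\mathbf E_zf(X_T)^2\le(\ell+K)f(z).$$
Since $Y(X)$ is a martingale and $|\Gamma|\le K$, we also have $\mathbf E_z|X_T-z|\le K+K(\mathbf E_zT)^{1/2}$.

By (7), $L(f^2+\nu\cdot\psi\nu)\ge\bar a$ in $D_s$. Using (3) and the Lipschitz bound on $\psi$, we obtain
$$\bar a\,\mathbf E_zT\le(\ell+K)f(z)+K+K(\mathbf E_zT)^{1/2}.$$
Thus $\mathbf E_zT\le K\ell\rho(z)$. Now (18) follows from $\mathbf P_z[\tau>t]\le\mathbf P_z[T<\tau]+\mathbf E_zT/t$.

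*Step 2. Conclusion.* Let $p^D_t$ be the kernel killed outside $D_s$. Split the time interval into three equal parts, and use symmetry, (8) and (18):
$$p_t^D(x,z)\le\mathbf P_x[\tau>t/3]\,\mathbf P_z[\tau>t/3]\max_{D_s\times D_s}p_{t/3}\le K\rho(x)\rho(z)\langle t\rangle^{-1-d/2}.$$
For a suitable $K$, (8) shows that $p_t(x,z)$ is negligible when $\langle t\rangle\le|x-z|^2/K$. Integrating in $t$ proves (10).

The first bound in (11) follows by summing (10) over $x$, with $\rho(x)\le2s$. For the second, (3) and (10) give $\mathbf P_z[X_\tau=y]\le K\rho(z)\langle y-z\rangle^{-d}$, and $\sum_{y\in\partial D_s}\langle y-z\rangle^{1-d}\le C\log R$. For the third, $\rho(x)\le\rho(z)+|x-z|$ gives $G(x,z)\le K\rho(z)^2\langle x-z\rangle^{1-d}$. The sum of $\langle x-z\rangle^{2-2d}$ over $B_R$ is at most $C\log R$. ∎

## 9. Proof of Proposition 10: A mean-value property on the cluster

If $s$ is bounded by a fixed power of $\log R$, then (12) follows from (10). We may therefore assume that $s$ exceeds each of the finitely many such powers that occur below.

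Put $g:=G_s(\cdot,z)$ and $\rho:=\rho_s(z)$. Fix a radial function $\eta\in C_c^\infty(B_1)$ with integral one, and write $\eta_\ell:=\ell^{-d}\eta(\cdot/\ell)$. Unlabelled sums are over $\mathcal C$.

*Step 1. From the ball to a smooth average.* Choose a radial $\bar U_1\in C_c^\infty(\mathbb R^d)$ that vanishes on $\partial B_1$ and solves $\bar a\Delta\bar U_1=1-|B_1|\eta_{1/8}$ in $B_1$. By the divergence theorem, its gradient vanishes on $\partial B_1$ as well. So $\bar U:=s^2\bar U_1(\cdot/s)$ satisfies
$$|\bar U|\le C\operatorname{dist}(\cdot,\partial B_s)^2,\qquad|\nabla^2\bar U|\le C.$$
Let $U$ be its expansion (6), anchored at $z$. By Lemma 8,
$$LU=1-|B_s|\eta_{s/8}+O(K/s)\quad\text{in }D_s.$$
The choice of anchor and the Lipschitz bound (7) give
$$|U(z)|\le K\rho^2,\qquad|U(y)|\le K+K|y-z|\quad\text{for }y\in\partial D_s.$$
Insert these three estimates into (3), and use the first two bounds in (11). The result is
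$$\Big|\sum g-|B_s|\sum\eta_{s/8}\,g\Big|\le K\rho^2.\tag{19}$$

*Step 2. Regularity near the origin.* The function $g$ is harmonic in $D_{2s/3}$. By (10), it is bounded there by $M:=K\rho s^{1-d}$.

By Lemma 5(c), there is a time $t=s^2/K$ such that a walk from $D_{s/4}$ leaves $B_{s/2}$ by time $t$ only with negligible probability. Optional stopping gives $|g-P_t(g1_{B_{s/2}})|\le M/R$ on $D_{s/4}$. By (9), the function $\tilde g:=g-g(0)$ therefore satisfies
$$|\tilde g(x)|\le KM|x|/s\quad\text{on }D_{s/4}.\tag{20}$$

*Step 3. From the smooth average to the center.* Let $K_0+1\le\ell\le s/8$. The function $\eta_\ell-\eta_{\ell/2}$ is radial and has integral zero. Hence it equals $\bar a\Delta\bar v$, where $\bar v=\ell^{2-d}\bar v_1(\cdot/\ell)$ and $\bar v_1$ is a fixed smooth function supported in $\overline{B_1}$.

Let $v$ be the expansion of $\bar v$ anchored at $0$, extended by zero outside $B_{2R}$. Both $v$ and $Lv$ are supported in $D_{2\ell}$, where $\tilde g$ is harmonic. Thus $\sum\tilde g\,Lv=\sum v\,L\tilde g=0$. Lemma 8 and (20) give
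$$\Big|\sum(\eta_\ell-\eta_{\ell/2})\tilde g\Big|\le K\ell^{-d-1}\sum_{D_{2\ell}}|\tilde g|\le KM/s.$$
Sum this over $\ell=s/8,s/16,\dots$ until $\ell$ falls below $2(K_0+1)$, and estimate the remaining average directly by (20). There are at most $C\log R$ terms, so $|\sum\eta_{s/8}\,\tilde g|\le KM/s$.

Lemma 7 with $F=1_{\mathcal C}-\theta$, together with a Riemann sum estimate, gives $\sum\eta_{s/8}=\theta+O(K/s)$. Therefore
$$|B_s|\,\Big|\sum\eta_{s/8}\,g-\theta g(0)\Big|\le Ks^{d-1}M\le K\rho.$$
Combined with (19), this proves (12).

*Step 4. General harmonic functions.* By (3), for $x\in D_s$,
$$h(x)=\sum_{y\in\partial D_s}\ \sum_{z\in D_s,\,z\sim y}G_s(x,z)\,a(zy)\,h(y).$$
Every site $z$ in this sum satisfies $|z|\ge s-1\ge3s/4$ and $\rho_s(z)\le2$. So (13) follows from (12). ∎

## 10. Proof of Lemma 5 and Proposition 6: Estimates on the environment and on spatial averages

*Proof of Lemma 5.* We use (F1)–(F3) and union bounds over the sites, and pairs of sites, of $B_{2R^4}$. Outside an event of negligible probability, the oscillation of $\phi$, the diameters of finite clusters and the variables $\mathcal M(x)$ are at most $K_0$ on this ball. In addition, $\operatorname{dist}_{\mathcal C}(x,y)\le C|x-y|$ there whenever $|x-y|\ge\log^2R$. For a closer pair, pass through a site of $\mathcal C$ whose distance from $x$ lies between $2\log^2R$ and $2\log^2R+1$. This proves (a).

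For $t\ge\max\{K_0,|x-y|\}$, the bound (8) follows from (F3). For $t<K_0$, apply (F4) with $\mu=K_0^{-1/2}$ to both kernels. For $K_0\le t<|x-y|$, apply (F4) with a small constant $\mu$; this bounds both kernels by $Ce^{-|x-y|/C}$. Thus (b) holds.

By (8), for a suitable $\ell=K\langle t\rangle^{1/2}$, the probability $\mathbf P_y[|X_{t'}-y|\ge\ell]$ is negligible, uniformly in $t'\le t$ and $y\in\mathcal C\cap B_{R^4}$. Applying the strong Markov property at the exit time from $B_{2\ell}(x)$ gives (c). ∎

*Proof of Proposition 6.* Let $Q^+$ consist of $Q$ and its neighbors. Let $\mathcal K$ be one plus the oscillation of $\phi$ on $\mathcal C\cap Q^+$ plus the largest diameter of a finite cluster meeting $Q^+$. By (F1) and (F2),
$$\|\mathcal K\|_q\le(Cq\log(2+\ell))^C\qquad(q\ge2).$$

*Step 1. Comparison with a local energy.* Fix $\xi\in\mathbb R^d$ with $|\xi|\le2$, and put
$$\mathcal E(u):=\sum_{xy\text{ meets }Q}a(xy)\big(u(x)-u(y)\big)^2,\qquad\mathcal E_*:=\min\{\mathcal E(u):u(x)=\xi\cdot x\text{ outside }Q\}.$$
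Define $\hat u$ on $\mathcal C$ as $\xi\cdot Y$ plus a constant. On each finite cluster, let $\hat u$ be the value of $\xi\cdot x$ at one of its sites. Then $L\hat u=0$ on all of $\mathbb Z^d$, and we can choose the constant so that $|\hat u-\xi\cdot x|\le C\mathcal K$ on $Q^+$. In particular, $\hat u$ minimizes $\mathcal E$ among the functions with its own values outside $Q$.

Choose the minimizer $u$ for $\mathcal E_*$ that equals $\hat u$ on the clusters contained in $Q$. The maximum principle for $u-\hat u$ gives $|u-\xi\cdot x|\le C\mathcal K$ on $Q^+$.

Exchanging the exterior values of $u$ and $\hat u$ produces a competitor for each of the two minimization problems. It affects only $C\ell^{d-1}$ edges, each of which contributes at most $C\mathcal K^2$. Hence $|\mathcal E(\hat u)-\mathcal E_*|\le C\mathcal K^2\ell^{d-1}$. By (4), it follows that
$$\Big|\sum_Q\xi\cdot\Gamma\xi-2\mathcal E_*\Big|\le C\mathcal K^2\ell^{d-1}.$$

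*Step 2. Sensitivity.* Resample one edge and use $u$ as a competitor in the new environment. This shows that $\mathcal E_*$ increases by at most $C\mathcal K^2$. Exchanging the two environments, we get
$$|\mathcal E_*-\mathcal E_*^{(e)}|\le C\mathcal K^2+C(\mathcal K^{(e)})^2.$$
The variable $\mathcal E_*$ depends on at most $C\ell^d$ edges. So (F5) gives $\|\mathcal E_*-\mathbb E\mathcal E_*\|_q\le Cq\ell^{d/2}\|\mathcal K\|_{2q}^2$. Since $d/2\le d-1$, Step 1 and polarization in $\xi$ yield
$$\Big\|\sum_Q(\Gamma_{ij}-2\theta\bar a\delta_{ij})\Big\|_q\le(Cq\log(2+\ell))^C\ell^{d-1}.$$

*Step 3. The volume.* Let $N$ be the number of sites of $Q$ joined to its complement by an open path. Then $0\le N-|\mathcal C\cap Q|\le C\mathcal K\ell^{d-1}$. Opening one edge increases $N$ by at most the size of one finite cluster contained in $Q$. Therefore $|N-N^{(e)}|\le C\mathcal K^d+C(\mathcal K^{(e)})^d$. As in Step 2, we obtain the same moment bound for $\sum_Q(1_{\mathcal C}-\theta)$.

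Finally, take $q=\log^2R$, apply Markov's inequality, and use a union bound over the polynomially many cubes. ∎

## 11. Proof of Lemma 7 and Theorem 4: Translating estimates on spatial averages into estimates on the second-order corrector

*Proof of Lemma 7.* Choose a site $x_{Q'}$ in every dyadic subcube $Q'$ of $Q$, down to single sites. If $Q''$ denotes the parent of $Q'$, then
$$\sum_QfF=f(x_Q)\sum_QF+\sum_{Q'\subsetneq Q}\big(f(x_{Q'})-f(x_{Q''})\big)\sum_{Q'}F.$$
The first term is at most $KM\ell^d$. There are $(\ell/\ell')^d$ cubes of side $\ell'$, and each contributes at most $CM\ell'\cdot K\ell'^{\,d-1}$. So each generation contributes at most $KM\ell^d$, and there are at most $C\log R$ generations. ∎

*Proof of Theorem 4.* Let $F:=(\Gamma-2\bar a\,\mathrm{Id})1_{\mathcal C\cap B_{R^4}}$. Proposition 6 with $\ell=1$ gives $|F|\le K$. Define
$$\psi:=\int_0^{R^2}P_tF\,dt,\qquad\text{so that}\qquad F+L\psi=P_{R^2}F.$$

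*Step 1. Decay of the semigroup.* Let $x\in\mathcal C\cap B_{R^2}$ and $t\le R^2$. By Lemma 5(c), there is a cube $Q\subset B_{R^3}$ containing $x$, with side a power of two of size $K\langle t\rangle^{1/2}$, outside of which $p_t(x,\cdot)$ has negligible mass.

By (8), (9) and symmetry, the restriction of $p_t(x,\cdot)$ to $\mathcal C\cap Q$ is bounded by $K\langle t\rangle^{-d/2}$ and has Lipschitz constant at most $K\langle t\rangle^{-(d+1)/2}$. Extend it to $Q$ with the same bounds. Since $F$ vanishes off $\mathcal C$, Lemma 7 gives
$$|P_tF(x)|\le K\langle t\rangle^{-1/2}.\tag{21}$$
For $t=R^2$, this is the second estimate in (7).

*Step 2. The Lipschitz bound.* Let $x,y\in\mathcal C\cap B_{2R}$ be distinct, and let $t\le R^2$. Split $P_{t/2}F=f_1+f_2$ into its parts inside and outside $B_{R^2}$. Since $|f_2|\le K$, Lemma 5(c) shows that $P_{t/2}f_2$ is negligible at $x$ and at $y$. By (21), $|f_1|\le K\langle t\rangle^{-1/2}$. Applying (9) to $P_{t/2}f_1$, we obtain
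$$|P_tF(x)-P_tF(y)|\le K|x-y|\,\langle t\rangle^{-1}.$$
Integration over $0\le t\le R^2$ costs one more logarithm and gives the first estimate in (7). ∎
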